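\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\real}{\mathbb R}
\newcommand{\zed}{\mathbb Z}
\newcommand{\Tri}{\mathcal T}
\newcommand{\pf}{\noindent{\em Proof: }}

\begin{document}

\title{NORMAL SPHERES AND UNKNOTS IN INCOMPRESSIBLE FLOWS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonsingular volume-preserving vector field on $S^3$ is tangent, to within any prescribed error, to an unknotted closed curve whose circulation is controlled by the flux through a sweepout. The proof uses only normal surfaces. It follows that a $C^0$-open and dense set of such fields have an unknotted closed orbit, and that every Reeb or nonsingular Beltrami field on $S^3$ has one whose circulation is at most half the min-max flux of the vorticity. This bound is sharp. In particular, the Weinstein conjecture for $S^3$ and its unknotted refinement are obtained without holomorphic curves or gauge theory.
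\end{abstract}

\maketitle

\section{Introduction}

Ever since Kelvin's vortex atoms it has been natural to ask which knots a fluid flow is obliged to contain. On $S^3$ there is only one candidate, since an irrational linear flow has just two closed orbits and both are unknotted. That the unknot really is forced has been proved in several settings, each time by a method peculiar to the setting. Wada \cite{Wad89} treated nonsingular Morse-Smale flows with round handles. Fomenko and Nguyen \cite{FN91} and Casasayas et al.\ \cite{CMAN} treated Bott-integrable flows. Hofer, Wysocki, and Zehnder \cite{HWZ96} treated Reeb flows with pseudoholomorphic curves. Etnyre and Ghrist \cite{EG99} then showed that a nonsingular real-analytic steady Euler flow on a Riemannian $S^3$ is either integrable or, up to scaling, a Reeb flow, and found an unknotted flowline in both cases.

Much has since been learned about the existence of closed orbits for Reeb, stable Hamiltonian, and Euler fields \cite{Tau07,HT09,CV17,Euler26}. It has also been learned that incompressibility alone forces no closed orbit at all: there are aperiodic volume-preserving flows on $S^3$ of class $C^1$ \cite{Kup96} and even $C^\infty$ \cite{Seifert26}. One might conclude that the unknot in a steady fluid is a product of the equations of motion, or of the contact geometry behind them.

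We show that its origin is topological. Every nonsingular incompressible flow on $S^3$ has unknotted closed flowlines up to an arbitrarily small error. Geometry is needed only to keep their length bounded as the error tends to zero.

\subsection{Incompressible flows and flux}

Throughout, $M$ is a closed connected oriented three-manifold with an auxiliary Riemannian metric, and $X$ is a nonsingular $C^\infty$ vector field with flow $\phi^t$. A knot is {\sc unknotted} if it bounds an embedded disc. The field $X$ is {\sc chain recurrent} if it has no trapping region: no compact set $R\neq\emptyset,M$ satisfies $\phi^t(R)\subset\operatorname{int}R$ for some $t>0$. This holds whenever $X$ preserves a volume form $\mu$. In that case $\omega=\iota_X\mu$ is closed, and $\int_S|\omega|$ is the total {\sc flux} through a surface $S$, counted without sign.

A {\sc height function} on $S^3$ is a Morse function with exactly two critical points. The {\sc width} of a 2-form $\omega$ on $S^3$ is
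\begin{equation}
W(\omega)=\inf_f\ \max_t\int_{f^{-1}(t)}|\omega| ,
\end{equation}
where $f$ ranges over height functions. This is the {\em trunkenness} of Dehornoy and Rechtman \cite{DR17}. When $M$ is a nontrivial connected sum, we define $W(\omega)$ instead as the infimum of the flux through embedded spheres which do not bound a ball.

\subsection{Statement of results}

Our main result is the following.

\begin{theorem}\label{thm_Main}
Let $X$ be a nonsingular chain recurrent vector field on $S^3$ or on a nontrivial connected sum. For every $\eps>0$ there is a smooth unknotted curve $\gamma:\real/\ell\zed\to M$ with $|\dot\gamma-X|<\eps$. If $X$ preserves a volume form $\mu$, and $\omega=\iota_X\mu$, then $\gamma$ can be chosen so that
\begin{equation}\label{eq_Main}
\Bigl|\int_\gamma\beta\Bigr|\ \le\ \tfrac12W(\omega)+\eps+\eps\,\ell\,\|\beta\|_{C^1}
\end{equation}
for every 1-form $\beta$ such that $d\beta=\kappa\omega$ for a function $\kappa$ with $|\kappa|\le1$.
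\end{theorem}

By \cite{Seifert26} the error cannot be removed. It can, however, be absorbed into the vector field.

\begin{theorem}\label{thm_Generic}
Among the nonsingular $\mu$-preserving vector fields on $S^3$, or on a nontrivial connected sum, those with an unknotted closed orbit contain a $C^0$-open and $C^0$-dense set.
\end{theorem}

The estimate (\ref{eq_Main}) is what produces closed orbits of $X$ itself.

\begin{theorem}\label{thm_Beltrami}
Let $X$ be a volume-preserving vector field on $S^3$, and let $\alpha$ be a 1-form with $\alpha(X)>0$ and $\iota_Xd\alpha=0$. Then $X$ has an unknotted closed orbit $K$ with
\begin{equation}\label{eq_Sharp}
\int_K\alpha\ \le\ \tfrac12W(d\alpha).
\end{equation}
\end{theorem}

This applies to the Reeb field of any contact form $\alpha$, tight or overtwisted. It also applies to any nonsingular Beltrami field, that is, any steady Euler flow parallel to its curl; here $\alpha$ is the metric dual of the velocity and $d\alpha$ is the vorticity. Equality holds in (\ref{eq_Sharp}) for the shortest Reeb orbit on every ellipsoid in $\real^4$. Further consequences, including one for the monodromy of fibred knots, appear in \S\ref{sec_Flowlines}.

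For Reeb fields on $S^3$, the existence of a closed orbit is Hofer's theorem \cite{Hof93}, and that of an unknotted one is \cite{HWZ96}. What is new in that case is the bound and the elementary proof. The closest antecedents of Theorem~\ref{thm_Main} are two. Dehornoy and Rechtman \cite[Theorem D]{DR17} found an unknotted closed orbit under the assumption that the infimum defining $W$ is attained. Calegari \cite{Cal00} introduced the directed, weighted triangulations that we use, and obtained a combinatorial Novikov theorem from them; his results concern the homotopy classes of directed loops, not their knot types. The treatment of sweepouts below is modelled on the thin position arguments of Gabai, Rubinstein, and Thompson \cite{Gab87,Rub95,Tho94}.

The idea of the proof is to push embedded spheres upstream. In a triangulation whose edges follow the flow (\S\ref{sec_Tri}), a sphere can always be pushed or simplified unless it carries a closed path running downstream, and such a path is an unknot. If there were no such paths, every sphere could be reduced to nothing, and the reduction would select one of its two sides in a way that is invariant under isotopy (\S\ref{sec_Patterns}). But a sweepout of $S^3$ exchanges the two sides of a small sphere (\S\ref{sec_Proof}).

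\section{Triangulations adapted to a flow}\label{sec_Tri}

We cut $M$ into tall thin flow boxes and pass to the dual triangulation. The construction is a fine version of the flow spines of Ishii \cite{Ish86}. For special polyhedra, their dual triangulations, and normal surfaces, see \cite{Mat07}.

\subsection{Flow spines}

Choose $T>0$ so that no closed orbit has period at most $4T$. Let $F$ be a finite disjoint union of closed transverse discs which meets every orbit segment of duration $T$. (Cover $M$ by flow boxes, cover each transversal in turn by small discs, and slide these along the flow off all earlier ones.) Enlarge $F$ slightly to $F'$, and identify each component of the pair $(F',F)$ with a pair of concentric Euclidean discs. Choose $\tau<T/4$ so that the flow embeds $F'\times[0,4\tau]$ in $M$. We call the slices of this product {\sc horizontal} and orbit segments {\sc vertical}.

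These data are now fixed. We introduce a small parameter $h$; the constants in $O(h)$ depend only on fixed data.

In each component of $F'$ take the triangular lattice of mesh $h$, with its points coloured $1,2,3$ so that neighbours differ. For each lattice point $x$ of colour $j$ within distance $h$ of $F$, let $D_x$ be the closed disc of radius $3h/5$ about $x$ in the slice $F'\times\{j\tau\}$. These discs are disjoint, and the projections of their interiors cover $F$. Successive visits of an orbit to the discs are at least $\tau$ apart, and every orbit segment of duration $2T$ meets the interior of a disc. For small $h$, no such segment meets the same disc twice. After a small perturbation of the circles $\del D_x$, no such segment meets three circles, and when it meets two, their projections along the flow cross transversally.

The {\sc skirt} of $x$ is obtained by flowing $\del D_x$ backward until it reaches the interior of a disc. Let $Y$ be the union of all discs and skirts. The components of $M-Y$ are open balls, the {\sc bricks}: the brick $x$ consists of the points whose forward orbits next meet the discs in the interior of $D_x$. By general position, $Y$ is a simple polyhedron with the following strata.
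\begin{itemize}
\item There is a {\sc face} for each component $U$ of the set of points of $\operatorname{int}D_x$ whose orbits next meet the discs in $\operatorname{int}D_y$. It consists of $U$ and the strips of the skirt of $x$ which hang from $U$, and it separates the bricks $x$ and $y$.
\item There is a {\sc triple line} wherever the skirt of $b$ lands on a disc $D_a$. It is horizontal, except that it continues vertically down the skirt of $a$ if it reaches $\del D_a$. It is adjacent to the bricks $a$, $b$, and $c$, where $D_c$ is the next disc above $\del D_b$.
\item There is a {\sc corner} for each orbit segment from $\operatorname{int}D_a$ to $\operatorname{int}D_d$ which in between meets the discs just at a point of $\del D_b$ and then a point of $\del D_c$. It is adjacent to the four distinct bricks $a,b,c,d$.
\end{itemize}

\begin{lemma}\label{lem_Special}
For small $h$, the faces are open discs and the triple lines are arcs. For each $x$, the boundaries of the regions $U\subset D_x$ have total length $O(h)$.
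\end{lemma}
\pf
A simple closed curve in $U$ bounds a disc in $D_x$. Flowing this disc to $D_y$ gives a tube of width $O(h)$ whose side misses all other discs. Thus any disc $D_z$ which enters the tube lies inside it. Such a $D_z$ cannot be met in the same passage through $F'\times[0,4\tau]$ as $D_x$ or $D_y$, since the projection of one disc never contains that of another. If it is met in an intermediate passage, then the discs at the neighbouring lattice points enter the tube too, and so on. The tube then contains a copy of a whole component of $F$, which is absurd for small $h$. Hence the tube is empty, and $U$ is simply connected.

If a triple line were a circle, a curve just outside the corresponding skirt would give a nonempty tube. Finally, the boundaries of the regions in $D_x$ lie in $\del D_x$ and in the projections of the circles met within time $2T$. Since the flow has bounded distortion over this time, there are boundedly many such projections, each of length $O(h)$.
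\qed

\medskip
In each face choose a {\sc centre} in $U$, and arcs from the centre to each side and each corner, disjoint except at the centre. We call these arcs {\sc spokes}. The three spokes ending on a triple line are to meet at one point of its horizontal part, and to be vertical where they run on a skirt. By placing the centre near $\del U$ and following $\del U$, we arrange that the horizontal part of each spoke is at most twice as long as $\del U$.

\subsection{The dual triangulation}\label{sec_Dual}

By Lemma~\ref{lem_Special}, $Y$ is dual to a triangulation $\Tri$ of $M$. Its vertices, edges, triangles, and tetrahedra correspond to the bricks, faces, triple lines, and corners. Each tetrahedron is embedded, although two vertices may be joined by several edges. Direct the edge dual to a face from $x$ to $y$, following the flow. This orders the vertices of every simplex, as $a<b<c$ and $a<b<c<d$ in the notation above. Let $L^+(x)$ and $L^-(x)$ be the subcomplexes of the link of $x$ spanned by the outgoing and the incoming edges.

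\begin{lemma}\label{lem_Weights}
The complexes $L^\pm(x)$ are nonempty and connected. If $X$ is chain recurrent, there are {\sc weights} $w_e>0$ on the edges such that $\sum w_ee$ is a cycle. If $X$ preserves $\mu$, one may take $w_e=\int_{U_e}|\omega|$, where $U_e$ is the horizontal part of the face dual to $e$.
\end{lemma}
\pf
The regions $U_e$ of the outgoing edges tile $D_x$, and neighbouring tiles give adjacent vertices of $L^+(x)$. The regions of the incoming edges, carried forward by the flow, also tile $D_x$, and neighbouring tiles give adjacent vertices of $L^-(x)$. This proves the first and last assertions.

Let $R$ be the closure of the union of the bricks reachable by directed paths from a given vertex. An orbit which misses all the circles runs through a directed sequence of bricks, and such orbits are dense. Hence $R$ is forward invariant. Each orbit in $R$ reaches the interior of a disc within bounded positive time, and is then interior to $R$. Chain recurrence forces $R=M$. Thus every edge lies on a directed loop, and the sum of these loops gives the weights.
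\qed

\medskip
In the volume-preserving case we always use the flux weights.

We position $\Tri$ as follows. In flow box coordinates $(z,t)$ centred on $D_x$, the brick $x$ contains the cylinder $\operatorname{int}D_x\times(-\tau,0)$. Put the vertex $x$ at a point $(0,t_x)$, where $t_x\in[-2\tau/3,-\tau/3]$ will be chosen later. The 2-skeleton in the brick is the cone from $x$ on the spokes to the sides. The cone is taken linearly near $x$, and so that the horizontal disc through $x$ is the cone on its boundary circle. This circle crosses once each edge of the link which joins $L^-(x)$ to $L^+(x)$, and misses the others.

We may take the half-edges at $x$ to be curves $t\mapsto(\theta(|t-t_x|)z_e,t)$, continued vertically to the centres of the faces. Here $\theta$ is a fixed smooth function on $[0,\infty)$ which is linear near $0$, positive away from $0$, at most $1$, and equal to $1$ beyond $\tau/4$. Then {\em every edge of $\Tri$ is $O(h)$-close in $C^5$ to an orbit segment.}

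\section{Patterns of spheres}\label{sec_Patterns}

This section is purely combinatorial. It uses only the ordering of the simplices of $\Tri$ and Lemma~\ref{lem_Weights}. We assume $\pi_1(M)\not\cong\zed$, as is the case in Theorem~\ref{thm_Main}.

\subsection{Patterns and moves}

A {\sc pattern} $P$ (the term is Dunwoody's; see \cite{Dun26}) consists of finitely many points in the interiors of the edges and, in each triangle, disjoint arcs joining these points in pairs. Patterns are considered up to isotopy. The {\sc weight} $w(P)$ is the sum over the points of the weights of their edges. There are only finitely many patterns of bounded weight.

A pattern meets the boundary of each tetrahedron in disjoint circles. Filling these with disjoint discs gives a closed embedded surface $S(P)$. We call $P$ {\sc spherical} if $S(P)$ is a possibly empty union of spheres; equivalently, if the neighbourhood of the graph $P$ in $S(P)$ is planar. A surface $S$ transverse to $\Tri$ has a pattern, obtained by intersecting it with the 2-skeleton and discarding closed curves interior to triangles. This pattern has the same neighbourhood in $S$ as in $S(P)$. Hence the pattern of a union of spheres is spherical.

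We use three moves. First, let $\pi=\{p,q\}$ be a {\sc pair}, by which we always mean two consecutive points on an edge. The {\sc pinch} $P/\pi$ is obtained by deleting $p$ and $q$ and, in each triangle containing that edge, joining the two arc ends at these points. Closed curves are discarded. The pair is {\sc admissible} if both $P$ and $P/\pi$ are spherical. It is {\sc returning} if $p$ and $q$ are joined by an arc in some triangle.

\begin{lemma}\label{lem_Pinch}
A pair $\{p,q\}$ of a spherical pattern is admissible if and only if $p$ and $q$ lie on different components of $S(P)$, or on the same disc of $S(P)$ in some tetrahedron. In particular, returning pairs are admissible.
\end{lemma}
\pf
Add to $S(P)$ a tube around the segment $[p,q]$. The resulting surface $S'$ has pattern $P/\pi$. If $p$ and $q$ are on different components, $S'$ is a union of spheres. Otherwise one component of $S'$ has Euler characteristic zero. If $p$ and $q$ lie on one disc in a tetrahedron, then a curve in that tetrahedron runs once over the tube and misses the pattern, and its complement in $S'$ is planar. If they lie on different discs in every tetrahedron, then $S'=S(P/\pi)$.
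\qed

\medskip
Second, two spherical patterns are related by a {\sc saddle} if they have the same points and differ in exactly two arcs of one triangle.

\begin{lemma}\label{lem_Zigzag}
Let $p,q,r$ be consecutive points, in either direction, on an edge of a spherical pattern. If $\rho=\{p,q\}$ is returning and $\pi=\{q,r\}$ is admissible, then $P/\rho$ and $P/\pi$ are joined by a sequence of saddles.
\end{lemma}
\pf
Number the triangles about the edge cyclically as $A_0,\dots,A_{m-1}$, with the arc $pq$ in $A_0$. Denote by $p_l,q_l,r_l$ the arc ends in $A_l$ at the three points. By Lemma~\ref{lem_Pinch} there is a union of spheres $S$ with pattern $P$ which contains an arc from $q$ to $r$ through the interior of a tetrahedron, say the one between $A_k$ and $A_{k+1}$. (If $q$ and $r$ are on different components of $S(P)$, first tube their discs together inside this tetrahedron.) Let $E\subset S$ be a disc neighbourhood of the union of this arc and the arc $pq$. The pattern crosses $\del E$ in the cyclic order
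\[
p_{m-1},\dots,p_1,\quad q_1,\dots,q_k,\quad r_k,\dots,r_0,\quad r_{m-1},\dots,r_{k+1},\quad q_{k+1},\dots,q_{m-1}.
\]

For $0\le i\le k\le j\le m-1$, let $Q_{ij}$ be the pattern which agrees with $P/\pi$ in $A_l$ for $i<l\le j$, and with $P/\rho$ elsewhere. It is obtained from $P$ by changes inside $E$. One joins $q_l$ to $r_l$ for $i<l\le j$, joins $p_l$ to $q_l$ for the other $l\neq0$, and attaches the remaining ends
\[
p_j,\dots,p_{i+1},\quad r_i,\dots,r_0,\quad r_{m-1},\dots,r_{j+1}
\]
to a single point. The chords form four nested families, which are disjoint in $E$ and separate no two of the remaining ends. Those ends occur in the cyclic order of their triangles, and each side of each chord lies in the same tetrahedron at both ends. Thus the neighbourhood of $Q_{ij}$ in $S(Q_{ij})$ embeds in $S$, and $Q_{ij}$ is spherical.

Changing $i$ or $j$ by one changes $Q_{ij}$ by a saddle or not at all. Finally, $Q_{kk}=P/\rho$, and $Q_{0,m-1}=P/\pi$ because the two pinches agree in $A_0$.
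\qed

\medskip
The third move pushes a sphere upstream. The {\sc tail} of a point is the initial vertex of its edge, and its {\sc rank} is its position counted from the tail. We say that $P$ has a {\sc cap} at $x$ if every edge leaving $x$ carries a point, and in every triangle with lowest vertex $x$ the two points of rank one with tail $x$ are joined by an arc. The cap consists of these points and arcs.

The {\sc flip} $P_x$ is then obtained by deleting the cap and adding a new last point to every edge entering $x$. In a triangle with middle vertex $x$, one arc end slides around the vertex. In a triangle with highest vertex $x$, a new arc joins the two new points.

The regular neighbourhoods of $L^+(x)$ and $L^-(x)$ are connected and complementary in a sphere, so they are discs. Therefore $S(P_x)$ is obtained from $S(P)$ by an isotopy which pushes one disc across $x$. Since the weights form a cycle, $w(P_x)=w(P)$. A cap at $y\ne x$ survives the flip at $x$, and the two flips commute.

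\begin{lemma}\label{lem_Flips}
A spherical pattern $P$ admits no infinite sequence of flips. All maximal sequences of flips from $P$ end at the same pattern $\bar P$, and use each vertex $x$ the same number $k_x(P)$ of times.
\end{lemma}
\pf
An infinite sequence would contain a loop, which we may suppose based at $P$. Counting points on an edge shows that the loop flips its two ends equally often. Hence it flips every vertex. Points leave an edge at one end and enter at the other, so on repeating the loop every point is eventually removed.

Consider an arc in a triangle $a<b<c$. An end on $bc$ is removed by sliding to $ab$. An end on $ab$ or $ac$ can be removed only if the arc joins $ab$ to $ac$. It follows that every arc has exactly one end on $ac$. The edges at the two ends of such an arc cross $S(P)$ in the same direction. Thus all edges cross a given component $\Sigma$ in the same direction. Since $\sum w_ee$ is a cycle, $\Sigma$ is nonseparating. On $S^3$ this is already a contradiction.

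In general, follow $\Sigma$ around the loop until it returns to itself. This gives a map $S^2\times S^1\to M$. The sphere crosses some vertex, and always crosses in the same direction, so the map has nonzero degree. Hence $\pi_1(M)$ is virtually cyclic. As $\Sigma$ is nonseparating, $\pi_1(M)$ also has $\zed$ as a free factor. So $\pi_1(M)\cong\zed$, contrary to assumption.

The second assertion follows from the commutation of flips, by induction on the length of the longest sequence from $P$.
\qed

\subsection{Circuits}

A returning pair is {\sc low} if its points are joined by an arc in a triangle whose lowest vertex is their tail. A low pair is disjoint from every cap.

Let $P$ be a pattern with no low pair. By an innermost arc argument, no arc in a triangle $a<b<c$ has both ends on $ab$ or both on $ac$. Consequently the arcs from $ab$ to $ac$ join points of equal rank, and these ranks form an initial segment $1,\dots,k$.

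We allow one pair $\{p,q\}$ of $P$ to be {\sc marked}, and write $p$ for the point nearer the tail. There are three kinds of {\sc step} between points of $P$:
\begin{itemize}
\item a {\sc level} step follows an arc between $ab$ and $ac$, in either direction;
\item a {\sc rising} step follows an arc from $ab$ or $ac$ to $bc$;
\item the {\sc marked} step follows the edge from $p$ to $q$.
\end{itemize}
A {\sc circuit} is a closed path of steps which includes a rising step and visits no point twice. If some closed path includes a rising step, then that step and a shortest return path form a circuit.

\begin{lemma}\label{lem_Sink}
Let $P$ be a nonempty pattern with no low pair and no circuit. Then $P$ has a cap. If a pair $\{p,q\}$ is marked, then either some cap misses this pair, or $p$ and $q$ have ranks one and two and $P$ can be flipped twice in succession at their tail.
\end{lemma}
\pf
Since there is no circuit, there is a point $u$ from which no rising step can be reached. If $p$ can be reached from $u$, replace $u$ by $q$. Let $x$ be the tail of $u$ and $k$ its rank.

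Every point reached from $u$ by level steps has tail $x$ and rank $k$. In each triangle with lowest vertex $x$ which contains such a point, its arc is not rising, and so is level. As $L^+(x)$ is connected, we reach the point of rank $k$ on every edge leaving $x$. Hence, for each $i\le k$, the points of rank $i$ are joined in every triangle with lowest vertex $x$. So $P$ can be flipped $k$ times at $x$.

Suppose the cap at $x$ meets the marked pair, so that $p$ has tail $x$ and rank one. If $k=1$, then $p$ can be reached from $u$. But then $u=q$, which has rank two. Thus $k\ge2$.
\qed

\subsection{A parity invariant}

We say that $\Tri$ {\sc has a circuit of weight} $w$ if some spherical pattern of weight $w$ with no low pair has a circuit, either with no pair marked or with an admissible pair marked.

\begin{prop}\label{prop_Parity}
Suppose that $\Tri$ has no circuit of weight at most $W_0$, and fix a vertex $x_0$. Then there is a function $I$, from spherical patterns of weight at most $W_0$ to $\zed/2$, such that:
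\begin{enumerate}
\item $I$ is unchanged by admissible pinches;
\item $I$ is unchanged by saddles;
\item a flip at $x$ changes $I$ if and only if $x=x_0$.
\end{enumerate}
\end{prop}
\pf
Set $I(\emptyset)=0$ and induct upon the weight. Assume that $I$ has been defined, with the three properties, on patterns of weight less than $w$. Let $P$ have weight $w$. We first claim that
\begin{equation}\label{eq_Exchange}
I(P/\rho)=I(P/\pi)\qquad\text{for $\rho$ returning and $\pi$ admissible.}
\end{equation}
If the pairs share exactly one point, this is Lemma~\ref{lem_Zigzag}. If they are disjoint, then $\rho$ is still returning in $P/\pi$. So $P/\pi/\rho=P/\rho/\pi$ is spherical, and both sides equal its value of $I$.

The pattern $\bar P$ of Lemma~\ref{lem_Flips} has no cap. By Lemma~\ref{lem_Sink} it has a low pair $\rho$. Define
\[
I(P)=I(\bar P/\rho)+k_{x_0}(P)\pmod 2 .
\]
By (\ref{eq_Exchange}) this is independent of $\rho$, and Item (3) holds by construction.

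\medskip\noindent{\em Proof of Item (1):}
Let $\pi=\{p,q\}$ be admissible for $P$. We induct upon the number of flips from $P$ to $\bar P$. By Lemma~\ref{lem_Sink}, with $\pi$ marked, one of three cases occurs.

\medskip\noindent{\bf Case 1:} {\em A cap, say at $x$, misses $\pi$.}

The cap persists in $P/\pi$, and $P_x/\pi=(P/\pi)_x$. So $\pi$ is admissible for $P_x$. By induction $I(P_x)=I((P/\pi)_x)$, and Item (3) gives $I(P)=I(P/\pi)$.

\medskip\noindent{\bf Case 2:} {\em $P$ has a low pair $\rho$.}

By (\ref{eq_Exchange}) it suffices to show that $I(P)=I(P/\rho)$. If $P$ has no cap, this is the definition. If $P$ has a cap, then the cap misses $\rho$, and Case 1 applies to $\rho$.

\medskip\noindent{\bf Case 3:} {\em The points $p,q$ have ranks one and two and tail $x$, and the double flip $P'=(P_x)_x$ is defined.}

For an edge $e$ leaving $x$, let $\pi_e$ be its first two points in $P$. For an edge $e$ entering $x$, let $\pi'_e$ be its last two points in $P'$.

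Some pair $\pi'=\pi'_e$ is admissible. Indeed, if $p$ and $q$ lie on different components, then so do the points of any $\pi'_e$. Otherwise $p$ and $q$ lie on one circle in the boundary of a tetrahedron $\sigma$. The vertex $x$ is not lowest in $\sigma$, since in that case $p$ and $q$ would lie on two distinct triangles cutting off $x$. So $\sigma$ has an edge $e$ entering $x$. The two flips change the circles in $\del\sigma$ by an isotopy across $x$, after which the points of $\pi'_e$ lie on one circle. Lemma~\ref{lem_Pinch} now applies.

Pinching all the $\pi_e$ in $P$, or all the $\pi'_e$ in $P'$, gives one and the same pattern $Q$. Once $\pi_e$ has been pinched, the pairs on the edges adjacent to $e$ in $L^+(x)$ are returning. Since $L^+(x)$ is connected, $Q$ is reached from $P/\pi$ by pinching returning pairs. Since $L^-(x)$ is connected, $Q$ is reached from $P'/\pi'$ in the same way. Hence
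\[
I(P/\pi)=I(Q)=I(P'/\pi')=I(P')=I(P).
\]
The third equality is the inductive hypothesis, and the last is Item (3) applied twice.

\medskip\noindent{\em Proof of Item (2):}
Let $P$ and $P'$ differ by a saddle in the triangle $A$. At most one matching of the points of $\del A$ has no arc with both ends on one side. So one of the patterns, say $P'$, has a returning pair $\rho$ whose arc lies in $A$.

If this arc belongs to $P$ as well, then $P/\rho$ and $P'/\rho$ differ by a saddle. If it does not, then $P/\rho=P'/\rho$. In both cases $\rho$ is admissible for both patterns, and Item (1) gives $I(P)=I(P')$.
\qed

\section{Proof of Theorem \ref{thm_Main}}\label{sec_Proof}

It remains to turn circuits into unknots and to compare weight with flux.

\begin{lemma}\label{lem_Unknot}
If $\Tri$ has a circuit of weight $w$, then there is a smooth unknotted curve $\gamma:\real/\ell\zed\to M$ with $|\dot\gamma-X|=O(h)$. In the volume-preserving case,
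\[
\Bigl|\int_\gamma\beta\Bigr|\le\tfrac12w+O(h)\,\ell\,\|\beta\|_{C^1}
\]
for all $\beta$ as in Theorem~\ref{thm_Main}.
\end{lemma}
\pf
Let $P$ carry the circuit. We draw $S(P)$ in a thin neighbourhood of $Y$, in the usual way for normal surfaces in a handle decomposition. Fix $\eta>0$, very small in terms of $h$ and $P$. A point with tail $x$ and rank $k$ gives a {\sc plate}. This is a slightly trimmed copy of the dual face, whose horizontal part is raised by $k\eta$ and whose vertical strips are moved outward by $k\eta$. The arcs of $P$ give thin bands along the triple lines, and the discs of $S(P)$ give small discs at the corners.

The graph $P$ is drawn along the spokes to the sides. A level step crosses a triple line horizontally. A rising step arrives horizontally, turns upward, and climbs vertically along a plate parallel to the skirt. These paths are disjoint because the level arcs occupy the lowest ranks and the rising arcs are nested. The marked step is a vertical segment of height $\eta$ between the centres of two adjacent plates.

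The circuit is thus an embedded polygon $C$ made of forward orbit segments and of horizontal paths just above the discs $D_x$. Between two successive rising steps it visits at most two plates of each face. By Lemma~\ref{lem_Special} and the choice of spokes, its horizontal length during each such visit is $O(h)$.

Next we find a disc bounded by $C$. If the marked step is not used, then $C$ is a simple closed curve on a sphere $\Sigma\subset S(P)$, and bounds two discs there.

If the marked step is used, the rest of $C$ is an arc $C'$ from $q$ to $p$ on a sphere $\Sigma$. By Lemma~\ref{lem_Pinch}, the plates of $p$ and $q$ meet the same small disc at some corner. The strip between the two plates over the spoke to this corner extends, near the corner, to a disc $\Delta$. Its interior misses $S(P)$, and its boundary consists of the marked step and an arc $C''\subset\Sigma$. The arc $C''$ meets the graph $P$ only at $p$ and $q$. So $C'\cup C''$ is a simple closed curve on $\Sigma$. Adding $\Delta$ to either of its complementary discs gives an embedded disc bounded by $C$.

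In the volume-preserving case, $d\beta$ vanishes on vertical strips and $|d\beta|\le|\omega|$. As $\eta\to0$, the horizontal parts of the plates converge to the regions $U_e$, and the areas of the bands, the small discs, and $\Delta$ tend to zero. Choosing the disc which has the smaller flux, we get from Stokes' Theorem that $|\int_C\beta|\le\frac12w+h\|\beta\|_{C^1}$ when $\eta$ is small.

Finally we straighten $C$. Let $D'_x$ be the concentric enlargement of $D_x$ with radius about $4h/5$. The flow boxes $D'_x\times[-\tau/3,\tau/3]$ are pairwise disjoint, and outside them $C$ is vertical. We may assume that $C$ misses their sides. Tilt the horizontal paths slightly and round the corners. Then $C$ meets each box in a braid of smooth graphs $z=z_i(t)$, which are constant for $|t|\ge\tau/9$.

Replace each $z_i(t)$ by $\chi(t)z_i(t)$. Here $0<\chi\le1$, $|\chi'|\le10/\tau$, $\chi=1$ near $\pm\tau/3$, and on $|t|\le\tau/9$ the function $\chi$ is a constant so small that all the slopes there are less than $h$. This is an isotopy of braids, so the resulting curve $\gamma$ is unknotted. Parametrized by flow time, it satisfies $|\dot\gamma-X|=O(h)$.

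Each strand has horizontal length $O(h)$ both before and after the isotopy. So the integral of $\beta$ along it changes by $O(h)\|\beta\|_{C^1}$. There is at least one strand and there are at most $3\ell/(2\tau)$, which gives the estimate.
\qed

\medskip
Call a function $f$ {\sc generic} if $Xf$, $X^2f$, $X^3f$, and $X^4f$ have no common zero. These are four conditions on a three-manifold, so generic functions are $C^\infty$-dense by jet transversality. For a surface $S$ write $w(S)=\sum w_e\,\#(e\cap S)$.

\begin{lemma}\label{lem_Flux}
Let $X$ preserve $\mu$, and let $S_t=f^{-1}(t)$ for a generic height function $f$ on $S^3$. Then, as $h\to0$,
\[
w(S_t)\le\int_{S_t}|\omega|+o(1)
\]
uniformly in $t$. The same holds for a single sphere in any $M$ which is a regular level of a generic function on a collar.
\end{lemma}
\pf
The edges are $C^5$-close to orbit segments of bounded duration. At each point of an edge, therefore, one of the first four derivatives of $f$ along it is bounded away from zero. By Rolle's Theorem each edge meets each $S_t$ at most $N$ times, with $N$ independent of $h$.

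For $z\in U_e$, let $o_z$ be the orbit segment through $z$ between the horizontal slices of the two vertices of $e$. Its duration is between $\tau/2$ and $3T$. Identify it with $e$ by an affine change of time; the two are then $O(h)$-close in $C^1$. The segments $o_z$ partition almost all of $M$. For a measurable set $Z$ meeting orbits discretely, put
\[
\Phi(Z)=\sum_e\int_{z\in U_e}\#(o_z\cap Z)\,|\omega| .
\]
Since $\omega$ is invariant, $\Phi(Z)$ is unchanged when $Z$ is moved injectively along orbits, and $\Phi(S_t)=\int_{S_t}|\omega|$. Let $Z_t$ be the set of points of the segments $o_z$ which correspond to points of $e\cap S_t$. Then $\Phi(Z_t)=w(S_t)$.

Fix $\delta>0$ and let $h$ be small. Near a point of $Z_t$ where $|Xf|>\delta$, the function $f$ is strictly monotone both on the orbit and on the edge path which shadows it. Such points can thus be moved injectively along orbits into $S_t$. They contribute at most $\Phi(S_t)$.

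The other points of $Z_t$ lie in $K_{t,\delta}=\{|f-t|\le\delta,\ |Xf|\le\delta\}$. They contribute at most
\[
\frac{2N}{\tau}\,\mu\bigl(\phi^{[-3T,3T]}(K_{t,\delta})\bigr).
\]
For $\delta=0$ this volume vanishes, by Sard's Theorem applied to the flow map $S_t\times\real\to M$. So it tends to zero with $\delta$. The convergence is uniform in $t$ by compactness, since $K_{s,\delta}\subset K_{t,2\delta}$ when $|s-t|\le\delta$. The proof for a single sphere is the same.
\qed

\medskip\noindent{\em Proof of Theorem~\ref{thm_Main}:}
By Lemma~\ref{lem_Unknot} it suffices to show, for all small $h$, that $\Tri$ has a circuit, of weight at most $W(\omega)+2\eps$ in the volume-preserving case.

\medskip\noindent{\bf Case 1:} {\em $M=S^3$.}

Take a generic height function $f$. In the volume-preserving case, choose it so that all its levels have flux less than $W(\omega)+\eps$; this is an open condition on $f$. By genericity and compactness there is a $\delta_0>0$ such that every orbit segment of duration $\tau/3$ contains a point where $|Xf|>\delta_0$. Choose the heights $t_x$ of \S\ref{sec_Dual} so that each vertex is such a point. Perturb $\Tri$ slightly into general position with respect to $f$, and put $W_0=\max_tw(S_t)$. In the volume-preserving case, Lemma~\ref{lem_Flux} gives $W_0\le W(\omega)+2\eps$ for small $h$.

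Follow the pattern of $S_t$ as $t$ increases. It is spherical, has weight at most $W_0$, and is empty at the beginning and at the end. A tangency with a triangle changes it by a saddle or not at all. A tangency with an edge changes it by an admissible pinch or the inverse of one.

It remains to consider the passage through a vertex $x$. The edges at $x$ make an angle $O(h)$ with $X$, and $|Xf|>\delta_0$ there. So the nearby levels can be made horizontal near $x$ by an isotopy during which they stay transverse to the edges. This isotopy changes their patterns only by saddles. By \S\ref{sec_Dual}, a horizontal disc just above $x$ forms a cap, and lowering it past $x$ is the flip at $x$.

Thus the empty pattern is joined to itself by admissible pinches, saddles, flips, and their inverses, with exactly one flip or inverse flip at each vertex. No function $I$ as in Proposition~\ref{prop_Parity} can exist. Hence $\Tri$ has a circuit of weight at most $W_0$.

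\medskip\noindent{\bf Case 2:} {\em $M$ is a nontrivial connected sum.}

Call a union of spheres essential if some component does not bound a ball. If such a surface has pattern $P$, then $S(P)$ is essential too, since it is obtained by compressions and by discarding spheres inside tetrahedra. Among the spherical patterns with $S(P)$ essential, choose one of least weight. In the volume-preserving case, Lemma~\ref{lem_Flux} shows that this weight is at most $W(\omega)+2\eps$ for small $h$.

Replacing $P$ by $\bar P$, we may assume that it has no cap. It has no returning pair, because pushing $S(P)$ across the corresponding bigon would reduce the weight. By Lemma~\ref{lem_Sink} it has a circuit.
\qed

\section{Unknotted closed flowlines}\label{sec_Flowlines}

We now pass from approximate flowlines to true ones.

\begin{lemma}\label{lem_Limit}
Let $\gamma_n:\real/\ell_n\zed\to S^3$ be unknots with $|\dot\gamma_n-X|\to0$ uniformly and with $\ell_n$ bounded. Then a subsequence converges in $C^1$ to an iterate of an unknotted closed orbit.
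\end{lemma}
\pf
Since $X$ is nonsingular, the $\ell_n$ are bounded away from zero. By the Arzel\`a-Ascoli Theorem a subsequence converges to a closed orbit $K$, traversed $k\ge1$ times. Eventually $\gamma_n$ lies in a tubular neighbourhood of $K$ with winding number $k$. If $K$ were knotted, $\gamma_n$ would be a satellite of $K$ with nonzero winding number, and hence knotted \cite[\S4D]{Rol76}.
\qed

\medskip\noindent{\em Proof of Theorem~\ref{thm_Beltrami}:}
Since $\iota_Xd\alpha=0$, we have $d\alpha=\kappa\omega$ for a smooth function $\kappa$. Differentiating gives $X\kappa=0$. So $X$ preserves the volume forms $(\kappa^2+n^{-2})^{1/2}\mu$. Their flux forms $\omega_n$ satisfy $|d\alpha|\le|\omega_n|$ and $\limsup W(\omega_n)\le W(d\alpha)$. Theorem~\ref{thm_Main}, applied with $\eps=1/n$, gives unknots $\gamma_n$ with
\[
\bigl(\min\alpha(X)-o(1)\bigr)\,\ell_n\ \le\ \int_{\gamma_n}\alpha\ \le\ \tfrac12W(d\alpha)+o(1)+o(1)\,\ell_n .
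\]
Hence the $\ell_n$ are bounded. Apply Lemma~\ref{lem_Limit} and pass to the limit in the second inequality.
\qed

\medskip
For the standard contact form on the ellipsoid whose principal orbits have actions $a\le b$, the width of $d\alpha$ is $2a$ \cite[\S3]{DR17}. So the constant in (\ref{eq_Sharp}) is optimal. On a nontrivial connected sum, the same proof gives a closed orbit satisfying (\ref{eq_Sharp}), some iterate of which is a $C^1$-limit of unknots.

Cieliebak and Volkov \cite{CV17} proved that a nonsingular steady Euler flow with real-analytic Bernoulli function can be rescaled to the Reeb field of a stable Hamiltonian structure. Such a field satisfies the hypotheses of Theorem~\ref{thm_Beltrami}. The main theorem of \cite{EG99} therefore follows as well.

\medskip\noindent{\em Proof of Theorem~\ref{thm_Generic}:}
Take $\gamma$ as in Theorem~\ref{thm_Main}. Choose tubular coordinates $(s,x,y)$ in which $\del_s=\dot\gamma$ along $\gamma$ and $\mu=ds\wedge dx\wedge dy$. Put $V=\del_s+x\del_x-y\del_y$. In a thin tube the closed form $\iota_{V-X}\mu$ has size $O(\eps)$. The radial homotopy gives it a primitive $\zeta$ of size $O(\eps r)$, where $r$ is the distance to $\gamma$; the constants do not depend on $\gamma$ once the tube is thin enough.

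Let $\chi$ be a fixed cutoff function, equal to $1$ near $0$, and for small $r_0$ define $X'$ by $\iota_{X'}\mu=\omega+d(\chi(r/r_0)\zeta)$. Then $X'$ preserves $\mu$, is $O(\eps)$-close to $X$, and has $\gamma$ as a hyperbolic closed orbit. For any field sufficiently $C^0$-close to $X'$, the return map to a small transversal is $C^0$-close to that of $X'$, and so has a fixed point by the fixed point index. The resulting closed orbit is a one-strand braid about $\gamma$, hence unknotted.
\qed

\medskip
Without any geometric hypothesis, the estimate (\ref{eq_Main}) still identifies what must happen in a flow which has no unknots.

\begin{cor}
A nonsingular volume-preserving field $X$ on $S^3$ has either an unknotted closed orbit, or an invariant probability measure $\nu$ such that $\int\beta(X)\,d\nu=0$ for every 1-form $\beta$ with $\iota_Xd\beta=0$.
\end{cor}
\pf
Take the curves $\gamma_n$ of Theorem~\ref{thm_Main} with $\eps=1/n$. If there is no unknotted closed orbit, then $\ell_n\to\infty$ by Lemma~\ref{lem_Limit}. Let $\nu$ be a weak limit of the normalized time measures on the $\gamma_n$. It is invariant, since $\int Xg\,d\nu=0$ for every smooth function $g$. Any $\beta$ as in the statement satisfies $d\beta=\kappa\omega$ with $\kappa$ bounded. Rescale $\beta$ and divide (\ref{eq_Main}) by $\ell_n$.
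\qed

\medskip
Taking $d\beta=\omega$, one sees that a uniquely ergodic volume-preserving flow on $S^3$ has zero helicity. Taubes \cite{Tau09} proved this with the Seiberg-Witten equations.

The sharp constant also has a purely knot-theoretic consequence. The {\sc trunk} of a knot \cite{Oza10} is the minimum, over height functions which are Morse on the knot, of the largest number of points in which it meets a level. It is at most twice the bridge number.

\begin{cor}
Let $B\subset S^3$ be a nontrivial fibred knot, with fibration $\theta:S^3-B\to\real/\zed$. Let $X$ be a volume-preserving field with $d\theta(X)>0$ off $B$, and suppose that $X=\del_s+b\,\del_\theta$ in tubular coordinates $(r,\theta,s)$ near $B$, for a constant $b>0$. Then $X$ has an unknotted closed orbit whose period under the monodromy is at most half the trunk of $B$. In particular, this period is at most the bridge number of $B$.
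\end{cor}
\pf
Let $\chi(r)$ increase from $0$ near $r=0$ to $1$ for $r\ge r_0$, and put
\[
\alpha=\chi\,d\theta+b(1-\chi)\,ds .
\]
Then $\alpha(X)>0$ and $\iota_Xd\alpha=0$. The form $d\alpha$ is supported in the tube $r\le r_0$ and has flux one through a meridian disc.

Take a height function which realizes the trunk and has distinct critical values on $B$. For small $r_0$, the orbits in the tube are locally $C^2$-close to $B$. They cross a level once near each transverse intersection with $B$, and at most twice near an extremum. So $W(d\alpha)$ is at most the trunk. Closed orbits in the tube wind about $B$ and are knotted. The unknot of Theorem~\ref{thm_Beltrami} therefore lies outside the tube, where $\alpha=d\theta$.
\qed

\medskip
The bound is attained by the Seifert flow of the $(p,q)$ torus knot, whose trunk is $2\min(p,q)$ and whose unknotted orbits have periods $p$ and $q$.

Two limitations should be noted. The method does not control the self-linking number of the unknot, which for Reeb fields is known from \cite{HWZ96}. Also, recurrence is used essentially, to supply the weights. We do not know whether the first assertion of Theorem~\ref{thm_Main} holds for every nonsingular vector field on $S^3$.

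\end{document}
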